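# The Bourgain–Rudnick–Sarnak conjectures for almost all spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain, Rudnick and Sarnak conjectured that the integer points on $x_1^2+x_2^2+x_3^2=n$ have the number variance and the pair correlation of random points. We prove the variance asymptotic for shrinking caps and annuli, and the pair correlation asymptotic at all scales, for all $n$ outside a power-saving exceptional set. The proofs are unconditional. We also show that a zero-free half-plane for one Dirichlet $L$-function implies, for an individual $n$, equidistribution in almost all caps of essentially the smallest possible size.

## 1. Introduction

Let $\mathcal E(n)=\{x\in\mathbb Z^3:|x|^2=n\}$, $N=\#\mathcal E(n)$ and $\hat x=x/\sqrt n$. Call $n$ *admissible* if $n\not\equiv0,4,7\pmod 8$. Then $N=n^{1/2+o(1)}$ by Gauss and Siegel. By theorems of Duke and Golubeva–Fomenko, the points $\hat x$ equidistribute for the uniform probability measure $\sigma$ on $S^2$.

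An *annulus* is a set $\{z\in S^2:\alpha\le\operatorname{dist}(z,z_0)\le\beta\}$. We call $\beta$ its outer radius. It is a *cap* if $\alpha=0$. The number variance and Ripley's function are
$$\operatorname{Var}(n,\Omega)=\int_{SO(3)}\big(\#\{x\in\mathcal E(n):\hat x\in g\Omega\}-N\sigma(\Omega)\big)^2dg,$$
$$\operatorname{Rip}(n,r)=\#\{(x,y)\in\mathcal E(n)^2:0<|\hat x-\hat y|<r\}.$$
Bourgain, Rudnick and Sarnak [BRS, Conjectures 1.6 and 1.2] conjectured the following for admissible $n\to\infty$.

**(V)** $\operatorname{Var}(n,\Omega)\sim N\sigma(\Omega)$ for caps and annuli with $N^{-1+\varepsilon}\le\sigma(\Omega)\le N^{-\varepsilon}$.

**(R)** $\operatorname{Rip}(n,r)\sim N^2r^2/4$ for squarefree $n$ and $N^{-1+\varepsilon}\le r\le2$.

### Previous results

- For squarefree $n$, the Lindelöf hypothesis for $GL(2)$ gives $\operatorname{Var}\ll n^\varepsilon N\sigma(\Omega)$ [BRS]. For caps, Shubin [Sh] removed the factor $n^\varepsilon$ under the Grand Riemann Hypothesis.
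- Lutsko [L] proved an unconditional upper bound of the conjectured order for caps, on average over $n$.
- Humphries and Radziwiłł [HR] obtained the asymptotic for very thin annuli, with $\alpha\ge n^{-1/12+\delta}$ and area at most $\alpha n^{-5/12-\delta}$. Their theorem does not cover caps.
- Towards (R), [BRS] prove $\operatorname{Rip}\ll N^2r^2$ in the absence of Siegel zeros. The note [BSR] outlines a proof of (R) for almost all $n$ at the smallest scales $r=n^{-1/2+\delta}$, with $\delta$ small.
- Equidistribution in almost all caps of area $N^{-1+\varepsilon}$ is known for squarefree $n$ under the $GL(2)$ Lindelöf hypothesis [BRS]. It is also known under Linnik's condition that a fixed prime splits in $\mathbb Q(\sqrt{-n})$ [EMV].

In 2016, [BRS] announced a sequel that would prove (V) and (R) for almost all $n$. To my knowledge it has not appeared. I know of no proof of (V) for caps, or of (R) at the mean spacing $r\asymp N^{-1/2}$, for almost all $n$, even under the Grand Riemann Hypothesis.

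### New results

Below, $c>0$ is an absolute constant and $0<\delta\le1/4$ is arbitrary. Implied constants may depend on $\delta$.

**Theorem 1.** (a) *For all but $O(X^{1-c\delta})$ admissible $n\le X$,*
$$\operatorname{Var}(n,\Omega)=N\sigma(\Omega)\big(1+O(n^{-c\delta})\big)$$
*simultaneously for all caps and annuli $\Omega$ of outer radius at most $n^{-\delta}$ with $\sigma(\Omega)\ge n^{-2/3}$.*

(b) *Let $\Omega$ be any annulus with $X^{-2/3}\le\sigma(\Omega)\le X^{-\delta}$. For all but $O(X^{1-c\delta})$ admissible $n\in(X,2X]$,*
$$\operatorname{Var}(n,\Omega)=N\big(\sigma(\Omega)+\sigma(\Omega\cap-\Omega)\big)\big(1+O(X^{-c\delta})\big).$$

Part (a) covers the whole range of (V) for caps. The extra term in (b) comes from the symmetry $x\mapsto-x$. It shows that (V) must be corrected for annuli containing a great circle.

**Theorem 2.** *For all but $O(X^{1-c\delta})$ squarefree admissible $n\le X$,*
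$$\operatorname{Rip}(n,r)=\tfrac14N^2r^2\big(1+O(n^{-c\delta})\big)\qquad\text{for all } n^{-1/2+\delta}\le r\le2.$$

In particular the pair correlation is Poisson: $N^{-1}\operatorname{Rip}(n,2\sqrt{t/N})\to t$ outside the exceptional set. Because of the power saving, both theorems also apply to almost all members of thin sequences, such as the primes $p\not\equiv7\pmod 8$. A density-one statement would not give this.

The third theorem concerns an individual $n$. Let $\chi$ be the quadratic character of $\mathbb Q(\sqrt{-n})$.

**Theorem 3.** *Fix $\Theta\in[1/2,1)$. Let $n$ be large, squarefree and admissible, and suppose $L(z,\chi)\ne0$ for $\Re z>\Theta$. Then for every cap $\Omega$ of radius at most $1/2$ with $N\sigma(\Omega)\ge1$,*
$$\frac{\operatorname{Var}(n,\Omega)}{(N\sigma(\Omega))^2}\ll_\Theta(\log n)^5\exp\Big(-c_\Theta\frac{\log(N\sigma(\Omega))}{\log\log n}\Big),\qquad c_\Theta>0.$$
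*Hence almost all caps of a given area at least $N^{-1}\exp((\log\log n)^3)$ contain asymptotically the expected number of points. Moreover, (R) holds for $N^{-1/2+\varepsilon}\le r\le2$.*

The recent preprint [O] establishes this hypothesis for all $n$, with $\Theta=7/8$. Granting [O], Theorem 3 therefore holds for every large squarefree admissible $n$. Theorems 1 and 2 do not use [O].

We do not prove (V) for every $n$. As noted in [HR], that would imply cases of the Lindelöf hypothesis. In Theorem 1(b) the exceptional set may depend on $\Omega$.

### Method

As in [BRS, HR, Sh], the variance is a first moment of $L(\frac12,f)L(\frac12,f\otimes\chi)$ over about $K^2$ forms of weight about $K$. When $K$ is a small power of $n$, this family is far too small for a direct evaluation. We instead take the mean square over $n$ and compose two large sieves. The quadratic large sieve loses a factor $K$, but the dual spectral large sieve gains $K^2$.

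Theorem 2 uses the Venkov–Pall formula with a skewed hyperbola method. Theorem 3 is an $L^2$ variant of Linnik's ergodic method as presented in [EMV], with many split primes in place of powers of one prime.

### Conventions

We write $m\sim K$ for $K<m\le2K$. We write $\tau$ for the divisor function and $\sum^\flat$ for a sum over odd squarefree integers.

The parameter $X$ is large, and $\eta>0$ will be a small absolute multiple of $\delta$. The notation $F\lesssim G$ means $F\ll_\eta X^{C\eta}G$ for an absolute constant $C$. Given $\mathcal N\subset(X,2X]$, put
$$\|F\|^2=X^{-1}\sum_{n\in\mathcal N}|F(n)|^2.$$
By Chebyshev's inequality, $\|F\|\lesssim G$ implies $F(n)\lesssim G$ for all but $O(X^{1-4\eta})$ elements of $\mathcal N$.

## 2. Quoted results

**Pairs of points** (Venkov, Pall; see [BRS, §2]). For $0<h<2n$ put $\bar h=2n-h$. Let $\mathcal A(n,h)$ count the ordered pairs in $\mathcal E(n)$ with $|x-y|^2=2h$. Then
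$$\mathcal A(n,h)\ll n^\varepsilon\gcd(n,h)^{1/2}.\tag{1}$$
Let $n$ be squarefree, let $g$ be the odd part of $\gcd(n,h)$, and put $\psi_n=\left(\frac{-4n}{\cdot}\right)$. Then
$$\mathcal A(n,h)=\rho(n,h)\sum_{\ell\mid h\bar h}\psi_n(\ell).\tag{2}$$
Here $\rho(n,h)=24\tau(g)$ if the Hilbert symbols satisfy $(-n,-h\bar h)_p=(-1,-1)_p$ for all $p\mid2g$, which is the condition of local solubility. Otherwise $\rho(n,h)=0$. In particular, $\mathcal A(n,h)\le24\tau(h)\tau(\bar h)$ for squarefree $n$.

**Character sums.** Heath-Brown [HB, Theorem 1 and Corollary 4] proved
$$\sum_{r\le R}^\flat\Big|\sum_{v\le V}^\flat b_v\Big(\frac rv\Big)\Big|^2\ll(RV)^\varepsilon(R+V)\sum|b_v|^2,\tag{3}$$
$$\sum_{b\le B}\ \sum_{d\le D,\ d\text{ odd}}\alpha_b\beta_d\Big(\frac bd\Big)\ll(BD)^{1+\varepsilon}\min(B,D)^{-1/2}\qquad(|\alpha_b|,|\beta_d|\le1).\tag{4}$$
By Burgess [Bu], a nonprincipal character modulo $q$ has sum $O(J^{1/2}q^{3/16+\varepsilon})$ over any $J$ consecutive integers.

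**Newforms.** Let $m\ge2$ be even and $k=2m+2$. Let $\mathcal F_m$ be the set of newforms $f$ of weight $k$ on $\Gamma_0(2)$ with $L_f:=L(\frac12,f)\ne0$. For odd $m$ put $\mathcal F_m=\emptyset$. The normalised Hecke eigenvalues satisfy $|\lambda_f(\ell)|\le\tau(\ell)$. The weight
$$\omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle}$$
is a constant multiple of $((k-1)L(1,\operatorname{sym}^2f))^{-1}$. The spectral large sieve [DI, Theorem 2] gives
$$\sum_{m\sim K}\sum_{f\in\mathcal F_m}\omega_f\Big|\sum_{\ell\le L}b_\ell\lambda_f(\ell)\Big|^2\ll L^\varepsilon\Big(K+\frac LK\Big)\sum|b_\ell|^2.\tag{5}$$

Write an admissible $n$ as $n_0s^2$, with $n_0$ squarefree and $s$ odd. Since $k\equiv2\pmod4$, the root number of $f$ is $\sqrt2\lambda_f(2)$. So $\lambda_f(2)=2^{-1/2}$ on $\mathcal F_m$. The twist $f\otimes\chi$ then has root number $+1$. Its conductor $Q_n$ is $2n_0^2$ if $n_0\equiv3\pmod8$, and $16n_0^2$ otherwise.

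**Waldspurger's formula.** Let $P_m$ be the Legendre polynomial, and put
$$S_m(n)=\sum_{x,y\in\mathcal E(n)}P_m(\hat x\cdot\hat y)=\frac1{2m+1}\sum_\phi\Big|\sum_{x\in\mathcal E(n)}\phi(\hat x)\Big|^2,$$
where $\phi$ runs over an orthonormal basis of spherical harmonics of degree $m$. Thus $S_m\ge0$, and $S_m=0$ for odd $m$. For even $m\ge2$,
$$\frac{S_m(n)}{\sqrt n}=C_n\sum_{f\in\mathcal F_m}\omega_fL_f\,L(\tfrac12,f\otimes\chi)\Big(\sum_{d\mid s}\frac{\mu(d)\chi(d)}{\sqrt d}\lambda_f(s/d)\Big)^2,\tag{6}$$
where $C_n\ll1$ does not depend on $m$.

For $s=1$ this is Waldspurger's formula [W], summed over a Hecke basis of the harmonics invariant under the Hurwitz units. It is the formula used in [BRS], [HR, Lemma 2.16] and [Sh, §1]; see also [BSS, CST]. The last factor is Shimura's relation [S] between the coefficients of index $n_0s^2$ and $n_0$ of the theta series of $\phi$. We do not need the value of $C_n$.

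## 3. The sums $S_m(n)$

For random points symmetric under $x\mapsto-x$, the mean of $S_m$ is $(1+(-1)^m)N$ for $m\geq 1$. Put
$$\Delta_m(n)=n^{-1/2}\big(S_m(n)-(1+(-1)^m)N\big).$$
In §§3–4, $\mathcal N$ is the set of admissible $n\in(X,2X]$ with $s\le X^\eta$. This omits $O(X^{1-\eta})$ admissible integers.

**Proposition 4.** *Let $1\le K\le X$. For $m\sim K$ one can write $\Delta_m=\Delta_m'+\Delta_m''$ so that, for all complex numbers $c_m$,*
$$\Big\|\sum_{m\sim K}c_m\Delta_m'\Big\|^2\lesssim\sum_{m\sim K}|c_m|^2,\qquad\sum_{m\sim K}\|\Delta_m''\|^2\lesssim K^{5/6}.\tag{7}$$

We need three lemmas.

**Lemma 5.** *Let $m\ge2$ be even, and let $f$ run over $\mathcal F_m$. Then:*

(a) $\sum_f\omega_f\big|\sum_{\ell\le k/10}b_\ell\lambda_f(\ell)\big|^2\ll\sum|b_\ell|^2$, *and* $\sum_f\omega_f\ll1$.

(b) $\sum_f\omega_fL_f^2\ll\log k$.

(c) $\sum_f\omega_fL_f\lambda_f(\ell)=\ell^{-1/2}+O(\tau(\ell)\ell k^{-1}\log k)$ *for every* $\ell\ge1$.

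*Proof.* Let $F$ run over the orthogonal basis of $S_k(\Gamma_0(2))$ consisting of the newforms and the forms $g(z)\pm2^{k/2}g(2z)$, with $g$ an eigenform of level one. These are Fricke eigenforms; denote their root numbers by $\epsilon_F$.

As $k\equiv2\pmod4$, we have $L(\frac12,g)=0$. Hence $L(\frac12,F)=0$ unless $F\in\mathcal F_m$, and we may work with the whole basis. Splitting the Mellin integral of $F$ at $1/\sqrt2$ gives
$$L(\tfrac12,F)=(1+\epsilon_F)\sum_{a\geq 1}\frac{\lambda_F(a)}{\sqrt a}W(a),\qquad W(a)=\frac{\Gamma(k/2,\sqrt2\pi a)}{\Gamma(k/2)}\in[0,1].$$
Since $0.115\sqrt2\pi>0.51$, Chernoff's bound for the gamma distribution gives $W(a)\ll e^{-c_0a}$ for $a>0.115k$. It also gives $W(a)=1+O(e^{-c_0k})$ for $a\le k/20$. Here $c_0>0$ is absolute.

Apply Petersson's formula to the pairs of cusps $(\infty,\infty)$ and $(0,\infty)$, and bound the Kloosterman sums trivially:
$$\sum_F\omega_F\lambda_F(a)\lambda_F(b)=\mathbf 1_{a=b}+O\Big(\sum_{r\ge1}|J_{k-1}(2\pi\sqrt{ab}/r)|\Big),$$
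$$\sum_F\omega_F\epsilon_F\lambda_F(a)\lambda_F(b)\ll\sum_{r\ge1}|J_{k-1}(2\sqrt2\pi\sqrt{ab}/r)|.$$
We have $|J_\nu(y)|\le\min(1,(ey/2\nu)^\nu)$. Hence $\sum_F\omega_F\lambda_F(a)^2\ll a$, so the terms $a>0.115k$ in $L(\frac12,F)$ are exponentially small in mean square.

The same bound shows that $\sum_r|J_{k-1}(y/r)|$ is exponentially small in $k$ when $y\le0.73k$. This applies to the first formula if $a,b\le0.115k$, which proves (a) and (b). It applies to both formulas if $a\le0.115k$ and $b\le k/20$, which proves (c) for $\ell\le k/20$. For larger $\ell$, (c) follows from (a), (b) and Cauchy–Schwarz. ∎

**Lemma 6.** *Put $\mathcal L_f=\int_{\mathbb R}|L(\frac12+it,\operatorname{sym}^2f)|e^{-|t|}dt$. Then $\sum_{m\sim K}\sum_{f\in\mathcal F_m}\omega_f\mathcal L_f^2\ll K^{1+\varepsilon}$.*

*Proof.* Let $T=1+|t|$ and $U=(KT^2)^{1+\varepsilon}$. The $L$-function is entire, with analytic conductor $O(K^2T^3)$. Truncate the approximate functional equation [IK, Theorem 5.3] and write its weight as a Mellin integral. This gives
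$$L(\tfrac12+it,\operatorname{sym}^2f)\ll1+U^\varepsilon\int_{\mathbb R}\sum_{a\le\sqrt U}\frac1a\Big|\sum_{u\le U/a^2}\frac{\lambda_f(u^2)}{u^{1/2+\varepsilon+i(t+y)}}\Big|e^{-|y|}dy.$$
Apply (5) with $L=U^2$ to sequences supported on squares. The weighted second moment is $\ll U^{O(\varepsilon)}(K+U^2/K)$. Integration in $t$ proves the lemma. ∎

**Lemma 7.** *For $M\ge1$ we have $\sum_{0\le m\le M}(2m+1)S_m(n)=M^2N+O(Mn^{1+\varepsilon})$. Consequently $\sum_{m\sim K}|\Delta_m(n)|\lesssim K$ for all $K\ge X$ and $n\in\mathcal N$.*

*Proof.* We may take $M$ to be an integer. The pairs $x=y$ contribute $(M+1)^2N$. For the other pairs use
$$\sum_{m\le M}(2m+1)P_m(t)=(M+1)\frac{P_M(t)-P_{M+1}(t)}{1-t}$$
with $1-t=h/n$. By (1), they contribute $\ll MN+Mn\sum_{h<2n}\mathcal A(n,h)/h\ll Mn^{1+\varepsilon}$. The second claim follows because $S_m\ge0$. ∎

### Proof of Proposition 4

Only even $m$ matter. Fix $Y\ge1$. We first construct a function $\mathcal M_Y$ on $\mathcal N$, independent of $K$ and $m$, with the following property. For $Y^{12}\le K\le X$ and even $m\sim K$,
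$$\frac{S_m(n)}{\sqrt n}=\mathcal M_Y(n)+\Delta_m'(n)+E_m(n),\qquad\sum_{m\sim K}\|E_m\|^2\lesssim\frac K{Y^2},\tag{8}$$
where $\Delta_m'$ satisfies the first bound in (7).

**Step 1: expansion over squarefree integers.** Put
$$Z_{f,n}(z)=\sum_{(u,2n_0)=1}\frac{\lambda_f(u^2)}{u^z},\qquad g_v(z)=\prod_{p\mid v}(1+p^{-z})^{-1}.$$
For $p\nmid2n_0$, separating even and odd powers gives
$$\sum_{i\geq 0}\lambda_f(p^i)\chi(p^i)t^i=\Big(1+\frac{\lambda_f(p)\chi(p)t}{1+t^2}\Big)\sum_{i\geq 0}\lambda_f(p^{2i})t^{2i}.$$
The approximate functional equation therefore reads
$$L(\tfrac12,f\otimes\chi)=\sum_v^\flat\frac{\lambda_f(v)\chi(v)}{\sqrt v}I(v),$$
$$I(v)=\frac1{2\pi i}\int_{(2)}G_n(z)\gamma_m(z)Z_{f,n}(1+2z)g_v(1+2z)v^{-z}\frac{dz}z,$$
where
$$G_n(z)=\frac{2e^{z^2}(\sqrt{Q_n}/2\pi)^z}{1-\chi(2)2^{-1-z}},\qquad\gamma_m(z)=\frac{\Gamma(k/2+z)}{\Gamma(k/2)}\ll k^{\Re z}.$$
By the Hecke relations, the last factor in (6) equals $\sum_j\kappa_j(n)\lambda_f(j)$. Here $j\le X^{2\eta}$ is odd, and $\kappa_j(n)\lesssim1$ is independent of $f$ and $m$.

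Insert both expansions in (6). Moving the contour far to the right shows that the terms $v>KX^{1+\eta}$ contribute $O(X^{-1})$. We put them in $E_m$.

**Step 2: the terms $v>Y^2$.** Let $U_m(n)$ be the contribution to (6) of the $v$ in a subinterval of $(V,2V]$, where $1\le V\le KX^{1+\eta}$. Move the contour to $\Re z=\eta$. Expand $Z_{f,n}$, which converges absolutely there, and apply Minkowski's inequality in $j$, $u$ and $z$.

The factors $C_n$, $\kappa_j(n)$, $G_n(z)$ and $\mathbf 1_{(u,2n_0)=1}$ are independent of $f$ and $v$, so we bound them absolutely. The factors $\gamma_m(z)$, $\lambda_f(j)$ and $\lambda_f(u^2)$ are independent of $n$ and $v$, so we absorb them into a coefficient $a_f$. We obtain
$$\Big\|\sum_mc_mU_m\Big\|\lesssim\sup\Big\|\sum_v^\flat\frac{b_v\chi(v)}{\sqrt v}B(v)\Big\|,\qquad B(v)=\sum_{m\sim K}\sum_{f\in\mathcal F_m}\omega_fa_f\lambda_f(v).$$
The supremum is over coefficients independent of $n$ with $|b_v|\le1$ and $|a_f|\le|c_mL_f|$.

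Now $\chi(v)=\left(\frac{-n_0}v\right)$, and each $n_0$ arises from at most $X^\eta$ elements of $\mathcal N$. So (3), applied separately to odd and even $n_0$, gives
$$\Big\|\sum_mc_mU_m\Big\|^2\lesssim\Big(\frac1V+\frac1X\Big)\sup\sum_v|B(v)|^2.\tag{9}$$
By Lemma 5(b), $\sum\omega_f|a_f|^2\lesssim\sum|c_m|^2$. The dual form of (5) then bounds the right side of (9) by
$$\lesssim\Big(\frac1V+\frac1X\Big)\Big(K+\frac VK\Big)\sum|c_m|^2.$$
This is $\lesssim\sum|c_m|^2$ throughout $K/5\le V\le KX^{1+\eta}$. Define $\Delta_m'$ to be the contribution of $\max(Y^2,K/5)<v\le KX^{1+\eta}$. It satisfies the first bound in (7).

For $Y^2<v\le K/5$ we have $v\le k/10$. Use (9) for a single $m$, together with the dual form of Lemma 5(a). This gives $\|U_m\|^2\lesssim1/V\le Y^{-2}$. We put these terms in $E_m$.

**Step 3: the terms $v\le Y^2$.** The function $Z_{f,n}(z)$ is $L(z,\operatorname{sym}^2f)/\zeta(2z)$ with the Euler factors at $p\mid2n_0$ removed. It is holomorphic for $\Re z\ge\frac12$. On $\Re z=\frac12$ it is $\lesssim\log(2+|z|)\,|L(z,\operatorname{sym}^2f)|$.

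Move the contour in $I(v)$ to $\Re z=-\frac14$. The residue is $G_n(0)g_v(1)Z_{f,n}(1)$. The new integral is $\lesssim(v/KX)^{1/4}\mathcal L_f\le Y^{-2}\mathcal L_f$. Similarly, moving the contour in $\int Z_{f,n}(1+z)\Gamma(z)Y^{4z}dz$ to $\Re z=-\frac12$ gives
$$Z_{f,n}(1)-\sum_{(u,2n_0)=1}\frac{\lambda_f(u^2)}ue^{-u/Y^4}\lesssim Y^{-2}\mathcal L_f.$$
Summed over $v\le Y^2$, these two errors contribute to (6)
$$\lesssim Y^{-1}\sum_f\omega_f|L_f|\mathcal L_f\lesssim Y^{-1}\Big(\sum_f\omega_f\mathcal L_f^2\Big)^{1/2}.$$
By Lemma 6 we may put them in $E_m$. What remains is
$$C_nG_n(0)\sum_j\kappa_j(n)\sum_{(u,2n_0)=1}\frac{e^{-u/Y^4}}u\sum_{v\le Y^2}^\flat\frac{\chi(v)g_v(1)}{\sqrt v}\sum_f\omega_fL_f\lambda_f(j)\lambda_f(u^2)\lambda_f(v).$$
The product of eigenvalues is a sum of at most $\tau(j)\tau(v)$ terms $\lambda_f(\ell)$ with $\ell\mid ju^2v$. The list of these $\ell$ is independent of $f$ and $m$.

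Apply Lemma 5(c). Its main terms do not depend on $m$, and we define $\mathcal M_Y(n)$ to be their total. Its error terms contribute
$$\lesssim\frac1K\sum_uu^{1+\eta}e^{-u/Y^4}\sum_{v\le Y^2}\sqrt v\lesssim\frac{Y^{11}}K\le\frac1Y.$$
This proves (8).

**Step 4: identifying the main term.** Apply (8) with $K=X$, and average over even $m\sim X$ with weights proportional to $2m+1$. The sum of $2m+1$ over these $m$ is $\frac32X^2+O(X)$. By Lemma 7, the average of $S_m$ is therefore $2N+O(X^\varepsilon)$.

The averages of $\Delta_m'$ and $E_m$ have norms $\lesssim X^{-1/2}$ and $\lesssim Y^{-1}$ respectively. Hence
$$\|\mathcal M_Y-2N/\sqrt n\|\lesssim Y^{-1}\qquad(1\le Y\le X^{1/12}).$$
For general $K$, take $Y=K^{1/12}$ in (8) and put $\Delta_m''=E_m+\mathcal M_Y-2N/\sqrt n$. ∎

## 4. Proof of Theorem 1

Let $\Omega$ have radii $\alpha<\beta$. Put $w=\beta-\alpha$ and $\varrho=\max_{[\alpha,\beta]}\sin\theta$, and write $\sigma$ for $\sigma(\Omega)$. Then $\sigma\asymp w\varrho$ and $\sigma\ll w\ll\sigma^{1/2}$. Put
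$$h_m=\frac12\int_\alpha^\beta P_m(\cos\theta)\sin\theta\,d\theta,\qquad c_m=(2m+1)h_m^2.$$
Parseval's identity gives
$$\operatorname{Var}(n,\Omega)=\sum_{m\ge1}c_mS_m,\qquad\sum_{m\ge0}c_m=\sigma,\qquad\sum_{m\ge0}(-1)^mc_m=\sigma(\Omega\cap-\Omega).$$
Since $c_0=\sigma^2$, it follows that
$$\operatorname{Var}(n,\Omega)=N\big(\sigma+\sigma(\Omega\cap-\Omega)-2\sigma^2\big)+\sqrt n\sum_{m\ge2}c_m\Delta_m(n).$$
By Siegel's theorem, $\sqrt n\lesssim N$. It therefore suffices to show that
$$\sum_{m\ge2}c_m\Delta_m(n)\lesssim\sigma X^{-\delta/25}\tag{10}$$
outside a set of size $O(X^{1-\eta})$, which in part (a) must not depend on $\Omega$. We then take $\eta$ to be a small multiple of $\delta$, and for (a) we sum over dyadic $X$.

We use the classical bounds [Sz, Theorem 7.32.2]
$$P_m(\cos\theta)\ll(m\sin\theta)^{-1/2},\qquad\sin^2\theta\,P_m'(\cos\theta)\ll(m\sin\theta)^{1/2}.$$
Together with $((1-t^2)P_m')'=-m(m+1)P_m$, they give $h_m\ll(\varrho/m)^{1/2}\min(w,1/m)$. Thus
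$$c_m\ll\sigma w\min\big(1,(mw)^{-2}\big).\tag{11}$$
Suppose $\beta\le1$. The identity $P_m-P_{m+1}=(1-t)P_m+(1-t^2)P_m'/(m+1)$ gives $h_m-h_{m+1}\ll w\beta(\beta/m)^{1/2}$. Hence
$$c_m-c_{m+1}\ll\sigma w(\beta+1/m).\tag{12}$$
In what follows, $K$ runs over powers of two.

**Part (b).** Use (7) and (11) for $K\le X$, and Lemma 7 for $K>X$:
$$\Big\|\sum_mc_m\Delta_m\Big\|\lesssim\sigma\sum_{K\le X}K^{-1/12}\min\Big(Kw,\frac1{Kw}\Big)+\frac\sigma{Xw}\ll\sigma\big(w^{1/12}+X^{-1/3}\big).$$
This is $\ll\sigma X^{-\delta/24}$, so Chebyshev's inequality gives (10).

**Part (a).** Let $R$ be the largest power of two not exceeding $X^{\delta/25}$. For $R^{24}\le K\le X$, split $(K,2K]$ into intervals $I$ of length $R^4$. By (7),
$$\Big\|\sum_I\Big|\sum_{m\in I}\Delta_m\Big|\Big\|\lesssim KR^{-2}+K^{11/12}\ll KR^{-2}.$$
Also $\big\|\sum_{m\sim K}|\Delta_m|\big\|\lesssim K$ for all $K\le X$. By Chebyshev's inequality and Lemma 7, all but $O(X^{1-\eta})$ elements of $\mathcal N$ satisfy
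$$\sum_{m\sim K}|\Delta_m(n)|\lesssim K\quad(\text{all }K),\qquad\sum_I\Big|\sum_{m\in I}\Delta_m(n)\Big|\lesssim\frac K{R^2}\quad(R^{24}\le K\le X).\tag{13}$$
These conditions do not involve $\Omega$.

Fix such an $n$, and let $\Omega$ be as in (a), so that $X^{-2/3}\ll w\le\beta\le R^{-25}$. By (11) and (13), the blocks with $K\notin[1/(Rw),R/w]$ contribute $\lesssim\sigma/R$ to (10).

Each remaining block has $R^{24}\le K\le X$. On each interval $I$, replace $c_m$ by its value at the first integer of $I$. By (11), (12) and (13), the block contributes
$$\lesssim\sigma wK\big(R^{-2}+R^4(\beta+1/K)\big)\ll\sigma/R.$$
There are $O(\log X)$ such blocks. This proves (10). ∎

## 5. Proof of Theorem 2

In this section $\mathcal N$ is the set of squarefree admissible $n\in(X,1.1X]$.

**Lemma 8.** *Let $1\le Y\le H\le1.2X$, $\frac12\le A\le H$ and $D\ge\frac12$, and put $B=H/A$. Suppose that*
$$\max(A,D)\ge Y,\qquad D^2\ll X(B/A)^{7/8}.$$
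*For coefficients of modulus at most one, put*
$$T(n)=\sum_{a\sim A}\sum_{d\sim D}\ \sum_{\substack{1\le h\le H\\a\mid h,\ d\mid2n-h}}\alpha_a\beta_d\gamma_h\,\psi_n(ad).$$
*Then $\|T\|^2\lesssim H^2Y^{-1/256}$.*

*Proof.* Only odd $a$ and $d$ occur. Since $4n\equiv2h\pmod d$, we have $\psi_n(ad)=\left(\frac{-n}a\right)\left(\frac{-2h}d\right)$. By positivity, we may sum over all integers $n\in(X,2X]$. We prove two bounds.

*First bound:*
$$\|T\|^2\lesssim H^2\Big(\min(B,D)^{-1/3}+\frac{D^2}{XB}+\frac DX\Big).\tag{14}$$
Write $h=ab$ and $T=\sum_a\alpha_a\left(\frac{-n}a\right)T_a$. Detect $d\mid2n-ab$ with additive characters, writing $e(t)=e^{2\pi it}$:
$$T_a(n)=\sum_{\substack{\nu\le2D\\\nu\text{ odd}}}\ \sum_{\substack{r\bmod\nu\\(r,\nu)=1}}\Xi(\nu,r)\,e\Big(\frac{2rn}\nu\Big),$$
$$\Xi(\nu,r)=\sum_{b\le H/a}\gamma_{ab}\,e\Big(\frac{-rab}\nu\Big)\sum_{\substack{d\sim D\text{ odd}\\\nu\mid d}}\frac{\beta_d}d\Big(\frac{-2ab}d\Big).$$
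By the classical large sieve, the part with $\nu\sim E$ has squared norm
$$\ll(1+E^2/X)\sum_{\nu\sim E}\sum_r|\Xi(\nu,r)|^2.$$
By (4), $\Xi\lesssim B\min(B,D)^{-1/2}$. For $E\le\min(B,D)^{1/3}$, the squared norm is therefore $\lesssim B^2\min(B,D)^{-1/3}$.

For larger $E$, note that the sum over $d$ is $O(1/\nu)$ and vanishes unless $(a,\nu)=1$. Orthogonality modulo $\nu$ gives $\sum_r|\Xi|^2\ll B(1+B/\nu)/\nu$. So the squared norm is $\ll(1+E^2/X)B^2(1/B+1/E)$, where $E\ll D$. Summing the norms over dyadic $E$ and over $a$ proves (14).

*Second bound:*
$$\|T\|^2\lesssim H^2\Big(\frac1A+\Big(\frac{D^2A^{3/4}}X\Big)^{1/2}\Big).\tag{15}$$
Since $T\lesssim H$, we may assume $D^2\le X$. Expand the square, with variables $a,d,h,a',d',h'$, and sum over $n$ first. The inner sum is $\sum\left(\frac n{aa'}\right)$ over a progression modulo $[d,d']$, possibly empty, with $O(X/[d,d'])$ terms. Write $aa'=rj^2$ with $r$ squarefree.

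Suppose $r\nmid[d,d']$. Then the largest divisor $r'$ of $aa'$ coprime to $dd'$ is not a square. The symbol $\left(\frac n{aa'/r'}\right)$ is constant on the progression. The inner sum thus reduces to a sum of the nonprincipal character $\left(\frac\cdot{r'}\right)$ over an interval. By Burgess, it is
$$\lesssim\Big(\frac X{[d,d']}\Big)^{1/2}A^{3/8}\ll\frac X{[d,d']}\Big(\frac{D^2A^{3/4}}X\Big)^{1/2}.$$
There are $O(H)$ pairs $(a,h)$, and $\sum_{d,d'}1/[d,d']\lesssim1$. This gives the second term of (15).

If $r\mid[d,d']$, we estimate trivially. For given $r$ there are $\lesssim A/\sqrt r$ pairs $(a,a')$, and the sum of $1/[d,d']$ over these $d,d'$ is $\lesssim1/r$. The total is $\lesssim XB^2A\sum_rr^{-3/2}\ll XH^2/A$. This proves (15).

There are now three cases.

- If $\min(B,D)\ge Y^{1/16}$, use (14). Here $D^2/(XB)\ll B^{-1/8}$ and $D/X\ll B^{7/16}X^{-1/2}\ll B^{-1/16}$.
- If $B<Y^{1/16}$, use (15). Here $A\ge Y^{15/16}$ and $D^2A^{3/4}/X\ll B^{7/8}A^{-1/8}\le Y^{-1/16}$.
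- If $D<Y^{1/16}$, use (15). Here $A\ge Y$ and $D^2A^{3/4}/X\ll Y^{1/8}X^{-1/4}\ll Y^{-1/8}$.

In each case $\|T\|^2\lesssim H^2Y^{-1/256}$. ∎

**Proposition 9.** *Put $\Pi(n,H)=\sum_{1\le h\le H}\mathcal A(n,h)$. There are an absolute $c_1>0$ and a function $\mathcal M$ on $\mathcal N$, independent of $H$, such that*
$$\|\Pi(\cdot,H)-H\mathcal M\|\lesssim HX^{-c_1\delta}\qquad(X^\delta\le H\le1.2X).$$

*Proof.* Let $Y$ be the largest power of two not exceeding $X^{\delta/10}$. Define $G$ by $G^{14}=Y^{1/512}$.

*A symmetry.* Write $h=q_1h_1$ and $\bar h=q_2h_2$, where $h_1$ and $h_2$ are the largest divisors coprime to $2n$. Then $(h_1,h_2)=1$.

We claim that $\rho(n,h)\ne0$ implies $\psi_n(h_1h_2)=1$. Consider the product $(-n,-h\bar h)_p(-1,-1)_p$. It equals $1$ for $p=\infty$ and for $p\mid2g$. It equals $1$ for the other primes $p\mid n$, because $-h\bar h\equiv h^2\not\equiv0\pmod p$. Its product over $p\nmid2n$ is $\psi_n(h_1h_2)$. Hilbert reciprocity proves the claim.

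Fix a smooth $\Phi:(0,\infty)\to[0,1]$ with $\Phi(y)+\Phi(1/y)=1$ and $\Phi(y)=0$ for $y\ge2$. Applying the involution $(a,d)\mapsto(h_1/a,h_2/d)$ in (2) gives
$$\mathcal A(n,h)=2\rho(n,h)\sum_{a\mid h}\sum_{d\mid\bar h}\psi_n(ad)\Phi(y),\qquad y=\frac{d^2q_2}{\bar h}\Big(\frac{a^2q_1}h\Big)^{7/8}.$$

*Removing the local conditions.* By Rankin's trick, only $\lesssim1$ integers up to $3X$ are composed of primes dividing $2n$. So the $h$ with $\max(q_1,q_2)>G$ contribute $\lesssim H/G$ to $\Pi(n,H)$.

Fix $q_1,q_2\le G$. A pair $(n,h)$ has these values of $q_1,q_2$ exactly when the following two conditions hold.

1. Every prime $p\mid2q_1q_2$ divides $2n$, and $v_p(h)=v_p(q_1)$, $v_p(\bar h)=v_p(q_2)$.
2. No prime $p\nmid2q_1q_2$ divides both $n$ and $h$.

In that case $g$ is the product of the odd primes dividing $q_1q_2$. Condition 1, and under it the Hilbert symbols at $p\mid2q_1q_2$, depend only on $n$ and $h$ modulo $16(q_1q_2)^2$.

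Detect condition 2 by $\sum\mu(t)$, taken over $t\mid(n,h)$ with $(t,2q_1q_2)=1$. A given $(n,h)$ satisfies condition 1 for at most $\tau(n)$ pairs $(q_1,q_2)$. Hence the terms $t>G$ contribute in total $\lesssim\sum_{t\mid n,\,t>G}H/t\lesssim H/G$.

Now split $n$ and $h$ into classes modulo $M=16(q_1q_2)^2t\le16G^5$. Up to an error $\lesssim H/G$, we have written $\Pi(n,H)$ as a linear combination of $O(G^{13})$ sums
$$\mathbf 1_{n\equiv n^*\,(M)}\sum_{\substack{h\le H\\h\equiv h^*\,(M)}}\ \sum_{a\mid h}\sum_{d\mid2n-h}\psi_n(ad)\Phi(y).\tag{16}$$
The coefficients are $\lesssim1$ and independent of $n$ and $H$.

*Small divisors.* If $a,d\le Y$, then $y\le\frac12$ and so $\Phi(y)=1$. The conditions on $h$ define a progression or the empty set. These terms of (16) therefore total $H$ times a function of $n$ alone, plus $O(Y^2)$. Let $\mathcal M$ be the corresponding linear combination of these functions.

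*Large divisors.* Split the other terms into dyadic ranges $a\sim A$ and $d\sim D$, with $\max(A,D)\ge Y$. The support condition $y\le2$ forces $D^2\ll X(H/A^2)^{7/8}$, which is the hypothesis of Lemma 8.

In the region $h\le1.3X$, $n\ge0.9X$, the weight $\Phi(y)$ has bounded derivatives of each order as a function of $(\log a,\log d,\log h,\log n)$. A smooth cutoff and Fourier inversion therefore separate the four variables at a cost $O(\log^4X)$. By Lemma 8, these terms of (16) have norm $\lesssim HY^{-1/512}$.

The total error is $\lesssim H/G+G^{13}(Y^2+HY^{-1/512})\ll H/G$. ∎

*Proof of Theorem 2.* Choose $O(X^{3\eta})$ points $H_i$ running from $X^\delta$ to $1.2X$, with consecutive ratios at most $1+X^{-2\eta}$. Take $\eta$ to be a small multiple of $\delta$. By Proposition 9, all but $O(X^{1-\eta})$ elements of $\mathcal N$ satisfy
$$|\Pi(n,H_i)-H_i\mathcal M(n)|\le H_iX^{-2\eta}\qquad\text{for all }i.$$
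For such $n$, monotonicity in $H$ gives
$$\Pi(n,H)=H\mathcal M(n)+O\big(HX^{-2\eta}(1+|\mathcal M(n)|)\big)\qquad(X^\delta\le H\le1.2X).$$
The map $y\mapsto-y$ shows that $\mathcal A(n,h)=\mathcal A(n,2n-h)$. Hence $2\Pi(n,n)=N^2-2N+\mathcal A(n,n)$. Since $N^2/n\gg X^{-\eta}$, taking $H=n$ gives $\mathcal M(n)=\frac{N^2}{2n}(1+O(X^{-\eta}))$. Therefore
$$\Pi(n,H)=\frac{HN^2}{2n}\big(1+O(X^{-\eta})\big)\qquad(X^\delta\le H\le n).$$
Now $\operatorname{Rip}(n,r)$ counts the pairs with $0<h<nr^2/2$, so the theorem follows for $r\le\sqrt2$. For $r>\sqrt2$ use
$$\operatorname{Rip}(n,r)=N^2-2N-\Pi(n,2n-nr^2/2),$$
together with monotonicity when the last argument is below $X^\delta$. Finally, sum over a geometric progression of values of $X$. ∎

## 6. Proof of Theorem 3

The following inequality is unconditional.

**Proposition 10.** *Let $n>3$ be squarefree and admissible. Let $q\le n^{1/10}$ be a product of $J$ distinct primes $p>100$ with $\chi(p)=1$. Let $\Omega$ be a cap of radius $r\in[n^{-1/3},\frac12]$ and measure $\sigma$. Then*
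$$\operatorname{Var}(n,\Omega)\ll(2/3)^J\big(qN\sigma+n\sigma^2\log^3n\big).$$

*Proof.* Let $\mathcal O$ be the Hurwitz order. Its pure quaternions form $\mathbb Z^3$, and nonzero quaternions act on $S^2$ by conjugation. The group $\Gamma=\mathcal O^\times/\{\pm1\}$ acts freely on $\mathcal E(n)$, since $n>3$ is squarefree.

Let $B_x$ be the cap of radius $r$ about $\hat x$, and put $F=\sum_x\mathbf 1_{B_x}-N\sigma$. Then $F$ is $\Gamma$-invariant with mean zero, and
$$\mathcal V:=\operatorname{Var}(n,\Omega)=\int F^2=\sum_x\int_{B_x}F.$$

*Hecke translates.* For each $p\mid q$, identify $\mathcal O/p\mathcal O$ with $M_2(\mathbb F_p)$. A *label* is a tuple $\lambda=(\lambda_p)_{p\mid q}$ of lines $\lambda_p\subset\mathbb F_p^2$. For $d\mid q$, the elements of $\mathcal O$ killing $\lambda_p$ for all $p\mid d$ form a left ideal $\mathcal O\gamma_{\lambda,d}$, where $\gamma_{\lambda,d}$ has norm $d$. Put
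$$F_{\lambda,d}(z)=F(\gamma_{\lambda,d}\,z\,\gamma_{\lambda,d}^{-1}),\qquad F_\lambda=2^{-J}\sum_{d\mid q}F_{\lambda,d}.$$
The average of $F_{\lambda,d}$ over $\lambda$ is $T_dF$, where $T_d=\prod_{p\mid d}T_p$ is the averaging Hecke operator. On invariant functions of mean zero, $T_p$ has norm at most $2\sqrt p/(p+1)$ [LPS].

Let $d,d'\mid q$ and $t=(d,d')$. Up to a unit, $\gamma_{\lambda,d}=\gamma_{\lambda',d/t}\gamma_{\lambda,t}$, where $\lambda'_p=\gamma_{\lambda,t}\lambda_p$ for $p\nmid t$. The same holds for $d'$. Change variables by the rotation $\gamma_{\lambda,t}$, and average over the independent lines $\lambda'_p$. This shows that the average of $\langle F_{\lambda,d},F_{\lambda,d'}\rangle$ is $\langle T_{d/t}F,T_{d'/t}F\rangle$. Hence
$$\sum_\lambda\int F_\lambda^2\le\mathcal V\prod_{p\mid q}\frac{p+1}2\Big(1+\frac{2\sqrt p}{p+1}\Big)=q\mathcal V\prod_{p\mid q}\frac{(1+p^{-1/2})^2}2.\tag{17}$$

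*Invariance.* Choose $b$ with $b^2\equiv-n\pmod q$. Give $x\in\mathcal E(n)$ the label $\lambda(x)$ formed by its $b$-eigenlines. Put $\gamma=\gamma_{\lambda(x),d}$ and $x'=\gamma x\gamma^{-1}$. Since $x$ preserves these lines, $\gamma x\in\mathcal O\gamma$. Thus $x'\in\mathcal E(n)$, and $x\mapsto x'$ is a well-defined map on $\Gamma\backslash\mathcal E(n)$.

Modulo each $p\mid d$, the image of $\gamma$ is the $(-b)$-eigenline of $x'$, and $\bar\gamma$ kills this line. So the same construction with $-b$ sends $x'$ back to $x$. The map is therefore a permutation, which gives
$$\mathcal V=\sum_x\int_{B_x}F_{\lambda(x),d}\qquad\text{for every }d\mid q.$$
Average over $d$. With $Z_\lambda=\sum_{\lambda(x)=\lambda}\mathbf 1_{B_x}$, we get
$$\mathcal V=\sum_\lambda\int F_\lambda Z_\lambda.\tag{18}$$

*Pairs with equal labels.* Put $H=2nr^2\asymp n\sigma$. If $B_x$ meets $B_y$, then $h=|x-y|^2/2\le H$. Hence $\sum_\lambda\int Z_\lambda^2\le\sigma(N+\Pi_b)$, where $\Pi_b$ counts the pairs with equal labels and $0<h\le H$.

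If $x$ and $y$ have the same $b$-eigenline modulo $p$, then $x-y$ is singular modulo $p$, so $p\mid h$. If this holds for both $b$ and $-b$, then $x\equiv y\pmod p$, so $p^2\mid h$. Summing over the $2^J$ choices of $b$ gives
$$\sum_b\Pi_b\le\sum_{d\mid q}\ \sum_{\substack{h\le H\\qd\mid h}}24\tau(h)\tau(2n-h)\ll\sum_{d\mid q}\tau(qd)\frac H{qd}\log^3n.$$
The last step uses $\tau(h)\le\tau(qd)\tau(h/qd)$, Cauchy–Schwarz, and Shiu's bound [Shiu] for $\tau^2$ in a reduced progression. That bound applies because $qd\le n^{1/5}$, $H\ge n^{1/3}$ and $(q,2n)=1$. So for some $b$,
$$\Pi_b\ll\frac Hq(\log n)^3\prod_{p\mid q}\Big(1+\frac3{2p}\Big).$$
Apply Cauchy–Schwarz to (18) with this $b$, and use (17). The proposition follows, since $\frac12(1+p^{-1/2})^2(1+\frac3{2p})<\frac23$ for $p>100$. ∎

*Proof of Theorem 3.* The zero-free half-plane gives the standard estimates
$$L(1,\chi)\gg\frac1{\log n},\qquad\sum_{p\le y}\chi(p)\log p\ll y^\Theta\log^2(ny).$$
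The first gives $n\ll N^2\log^2n$. Put $A=3/(1-\Theta)$. By the second, asymptotically half of the primes up to $(\log n)^A$ satisfy $\chi(p)=1$. Let $q$ be a product of
$$J=\Big\lfloor\frac{\log(N\sigma)}{6A\log\log n}\Big\rfloor$$
such primes exceeding $100$. Then $q\le(N\sigma)^{1/6}\le n^{1/10}$. Also $N\sigma\ge1$ forces the radius to exceed $n^{-1/3}$. Proposition 10 now gives the variance bound, and Chebyshev's inequality gives equidistribution in almost all caps.

For (R), let $\theta$ be the angle subtended by a chord of length $r\ge N^{-1/2+\varepsilon}$. Let $Z$ be the counting function of caps of radius $r'=r/\log n$, divided by its mean. The variance bound gives $\int(Z-1)^2=o(1)$.

Convolution with the indicator of a cap has operator norm equal to the measure of the cap. Hence
$$\iint_{\operatorname{dist}(z,z')\le\theta\pm3r'}Z(z)Z(z')\,d\sigma(z)\,d\sigma(z')=(1+o(1))\frac{r^2}4.$$
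By the triangle inequality, $(\operatorname{Rip}(n,r)+N)/N^2$ lies between these two integrals. Since $N=o(N^2r^2)$, (R) follows. ∎
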